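\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\Ho}{H}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\sym}{\mathfrak S}
\newcommand{\reg}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\wt}{\widetilde}
\newcommand{\ph}{\mathsf h}
\newcommand{\pv}{\mathsf v}
\newcommand{\pp}{\mathsf p}
\newcommand{\ps}{\mathsf s}

\newtheorem{prop}{Proposition}[section]
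\newtheorem{lemma}[prop]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corD}{Corollary D}

\begin{document}
\title[Autoequivalences of Hilbert schemes of points]{Infinitely generated groups of derived autoequivalences of Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective surface containing an elliptic curve whose normal bundle has degree zero and large or infinite order. We construct spherical functors from the derived category of this curve to $\D^b(X^{[n]})$ out of exceptional complexes of multigraded modules. For $n\ge5$ the induced twists have no common finitely generated field of definition. It follows that $\Aut(\D^b(X^{[n]}))$ is not finitely generated, even modulo its identity component. This applies to the blow-up of the plane in nine or more general points and to elliptic surfaces with a highly multiple smooth fibre.
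\end{abstract}
\maketitle

\section{Introduction}

The Hilbert schemes $X^{[n]}$ of points on a smooth projective surface $X$ are one of the main sources of non-standard derived autoequivalences in higher dimension. By means of the Bridgeland--King--Reid--Haiman equivalence
\begin{equation}\label{BKRH}
\D^b(X^{[n]})\cong \D^b_{\sym_n}(X^n)
\end{equation}
of \cite{BKR} and \cite{Hai}, every autoequivalence of $\D^b(X)$ induces one of $\D^b(X^{[n]})$; see \cite{Plo}. Further autoequivalences are known for K3, abelian and Enriques surfaces; see \cite{Add}, \cite{PS}, \cite{Mea}, \cite{KS}. For an arbitrary surface, Krug \cite{Kru1}, \cite{Kru2} lifted Nakajima operators to $\P$-functors and obtained $\lceil n/2\rceil$ autoequivalences, which we call the \textit{Nakajima twists}.

Let $\Aut^{st+H}(\D^b(X^{[n]}))$ be the group generated by the Nakajima twists and the \textit{standard} autoequivalences, that is, shifts, automorphisms and tensor products by line bundles. If $\omega_X$ is ample or anti-ample, the surface itself has only standard autoequivalences. For such surfaces it is conjectured in \cite[Section 5.9]{Kru2} that $\Aut^{st+H}$ is the whole group when $n=2,3$. For each larger $n$, finitely many further autoequivalences attached to the diagonals are predicted there.

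This raises the question whether $\Aut(\D^b(X^{[n]}))$ can in general be generated by the symmetries of the surface and a finite list of twists. We show that the answer is negative already for the first rational surfaces beyond the del Pezzo range.

\subsection{Main results}
Throughout, $D\subset X$ is a smooth connected curve of genus one whose normal bundle $N=\reg_D(D)$ has degree zero. We denote by $m\in\{1,2,\dots,\infty\}$ the order of $N$ in $J:=\Pic^0(D)$. There are three basic examples.
\begin{enumerate}
\item $X$ is the blow-up of $\P^2$ in at least nine points and $D$ is the strict transform of the cubic through the first nine. Here $m$ exceeds any given bound if the points are general, and $m=\infty$ if they are very general. In the latter case $X$ has only standard autoequivalences; see \cite{HK}.
\item $X$ is an elliptic surface and $mD$ is a multiple fibre; see \cite[Section III.8]{BHPV}. This includes minimal surfaces of Kodaira dimension one.
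\item $X=\P(\reg_D\oplus N)$ is an elliptic ruled surface.
\end{enumerate}
Blowing up points outside of $D$ gives further examples.

In Section \ref{definition} we associate a Fourier--Mukai transform
\[
H_W\colon \D^b(J)\to \D^b(X^{[n]})
\]
to every $\sym_n$-equivariant complex $W$ of $\Z^n$-graded $\C[y_1,\dots,y_n]$-modules which is \textit{$\ell$-small}. This means that $W$ is finite-dimensional and that its degrees lie in
\[
B_\ell:=\bigl\{a\in\{0,\dots,\ell-1\}^n\mid \min\nolimits_i a_i=0\bigr\}\,.
\]

\begin{theoremA}
Let $n\ge2$ and $m>2\ell$. If $W$ is exceptional as a complex of graded modules, then $H_W$ is spherical. Its cotwist is the composition of the translation by $N$, the tensor product by a line bundle, and the shift $[1-2n]$.
\end{theoremA}

We denote the induced twist by $T_W\in\Aut(\D^b(X^{[n]}))$. The simplest choice $W=\C$ shows that the ampleness hypothesis in Krug's conjecture cannot be replaced by the absence of non-standard autoequivalences of the surface.

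\begin{corB}
If $m\ge3$, then $\Aut^{st+H}(\D^b(X^{[n]}))\ne\Aut(\D^b(X^{[n]}))$ for every $n\ge2$.
\end{corB}

For a smooth projective variety $Y$, the identity component $\Pic^0(Y)\rtimes\Aut^0(Y)$ is a normal subgroup of $\Aut(\D^b(Y))$; see \cite[Th\'eor\`eme 4.18]{Rou}. We denote the quotient by $\pi_0\Aut(\D^b(Y))$. If $Y$ is defined over a subfield $F\subset\C$, then $\Aut(\C/F)$ acts on this group by conjugating kernels. Our main result is

\begin{theoremC}
Let $n\ge5$.
\begin{enumerate}
\item If $300\le m\le\infty$, the group $\pi_0\Aut(\D^b(X^{[n]}))$ is not finitely generated.
\item Let $m=\infty$ and let $X$ and $D$ be defined over $F\subset\C$. Then every $\sigma\in\Aut(\C/F)$ which moves an algebraic number acts non-trivially on $\pi_0\Aut(\D^b(X^{[n]}))$.
\end{enumerate}
\end{theoremC}

If $F$ is a number field, the twists used for the second part are defined over $\overline\Q$. Hence $\operatorname{Gal}(\overline\Q/F)$ permutes them faithfully. The twists also have a consequence for Bridgeland stability conditions.

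\begin{corD}
If $X$ is rational, $m\ge300$ and $n\ge5$, then $\Stab(X^{[n]})$ has infinitely many connected components.
\end{corD}

\subsection{Structure of the proof}
We turn $W$ into a complex on a thickening of $D^n\subset X^n$ by substituting the equation of $D$ in the $i$-th factor for $y_i$. Then we tensor it by $\cL^{\boxtimes n}$ for $\cL\in J$. A non-trivial line bundle of degree zero on $D$ has no cohomology. Since $N$ has large order, the $\Ext$-groups on $X^n$ therefore separate the multidegrees, although no torus acts on $X$. For exceptional $W$, all that remains of the self-extensions is $\Ho^*(D^n,\reg)=\wedge^*\C^n$. The $\sym_n$-invariants of this algebra are the self-extensions of a point on a curve, which leads to Theorem A.

A finitely generated group of autoequivalences is defined over a finitely generated field. Thus, for Theorem C we need exceptional complexes with large fields of definition. We obtain them from rigid solutions of matrix equations. Encoding the equations takes four of the $n$ gradings, and a fifth is needed for the condition $\min_i a_i=0$.

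\subsection{Relation to earlier work}
The computation of the invariants of $\wedge^*\C^n$ is the one behind the curve case of \cite{Kru2}. Twists along box powers were studied by Ploog and Sosna \cite{PS}. The passage from exceptional to spherical objects goes back to Seidel and Thomas \cite{ST}, and spherical twists in families go back to Horja \cite{Hor}.

To encode equations we use von Staudt's constructions, as in Mn\"ev's universality theorem; see \cite{LV}, and \cite{KPY} for a version with matrices. Payne \cite{Pay} and Schmiermann \cite{Sch} applied that theorem to produce arbitrary singularities on moduli spaces of toric bundles and of $\Z^4$-graded modules. We need instead objects without any higher self-extensions.

Projective varieties with a discrete automorphism group that is not finitely generated were found in \cite{Les} and \cite{DO}. Theorem C does not rely on automorphisms. Disconnected stability manifolds appear in \cite{Nor} and \cite{OY}. Galois actions are used for this purpose in the latter paper, as they are in our proof of Corollary D.

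\smallskip\noindent
\textbf{Convention.} Varieties are defined over $\C$. Autoequivalences are $\C$-linear and exact, and we identify them with the isomorphism classes of their Fourier--Mukai kernels. We usually suppress the equivalence \eqref{BKRH}.

\section{Definition of the functors}\label{definition}

\subsection{Spherical functors}
Let $H$ be a Fourier--Mukai transform between smooth projective varieties, with adjoints $H^L$ and $H^R$. Its \textit{cotwist} and \textit{twist} are
\[
C=\cone(\id\to H^RH)\quad,\quad T=\cone(HH^R\to\id)\,,
\]
where the cones are formed on the level of kernels. We call $H$ \textit{spherical} if $C$ is an equivalence and there is an isomorphism $H^R\cong CH^L$. In this case $T$ is an equivalence and
\begin{equation}\label{TH}
TH\cong HC[1]\,;
\end{equation}
see \cite[Theorem 1 and Section 1.3]{Add}. Precomposing $H$ with an autoequivalence does not change $T$.

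\subsection{Multigraded modules}
A \textit{representation} of a poset consists of vector spaces $W_a$ and compatible linear maps $W_a\to W_b$ for $a\le b$. We grade $S=\C[y_1,\dots,y_n]$ by $\Z^n$, with $\deg y_i$ the $i$-th unit vector. Graded $S$-modules are then the same as representations of the poset $\Z^n$.

An $\ell$-small complex is a bounded complex of finite-dimensional graded $S$-modules which vanish in the degrees outside of $B_\ell$. It is \textit{symmetric} if it is equipped with a linearisation for the permutation action of $\sym_n$ on $S$ and $\Z^n$. We write $\Ext^*(W,W')$ for the $\Ext$-groups in the category of graded modules, ignoring linearisations. We call $W$ \textit{exceptional} if $\Ext^*(W,W)=\C$.

For $\ell$-small complexes these groups may also be computed in the category of representations of $B_\ell$. Indeed, extension by zero from $B_\ell$ to $\N^n$ preserves injectives, and extension by zero from $\N^n$ to $\Z^n$ preserves projectives.

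\subsection{The Fourier--Mukai kernel}\label{kernel}
From now on let $n\ge 2$ and $m>2\ell$. The divisors $D_i=\pr_i^{-1}(D)$ define a flat $\sym_n$-equivariant morphism $X^n\to[\mathbb A^n/\mathbb G_m^n]$. Pull-back along it is an exact functor $G\mapsto\wt G$ from finitely generated graded $S$-modules to coherent sheaves on $X^n$. It sends
\begin{itemize}
\item the free module with a generator in degree $a$ to $\reg(-\sum_ia_iD_i)$,
\item the simple module in degree $a$ to the line bundle $N^{-a_1}\boxtimes\dots\boxtimes N^{-a_n}$ on $D^n$,
\item the module $S/(y_1^\ell,\dots,y_n^\ell)$ to $\reg_Z$, where $Z:=(\ell D)^n$.
\end{itemize}
In particular, $\wt W$ is a complex of $\reg_Z$-modules if $W$ is $\ell$-small.

The line bundles $N^{-j}$ with $0<j<\ell$ have no cohomology. Hence the restriction maps
\begin{equation}\label{restriction}
\Ho^*(\reg_{\ell D})\to\Ho^*(\reg_D)\quad,\quad \Pic(J\times\ell D)\to\Pic(J\times D)\quad,\quad\Pic(\ell D)\to\Pic(D)
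\end{equation}
are bijective. Let $\cP$ be the extension to $J\times \ell D$ of a Poincar\'e bundle, and let $\cL_p$ be its fibre over $p\in J$. The tensor product $\cP^{\boxtimes n}$ of the $n$ pull-backs of $\cP$ to $J\times Z$ has a natural $\sym_n$-linearisation. For a symmetric $\ell$-small complex $W$ we define
\[
H_W\colon\D^b(J)\to\D^b_{\sym_n}(X^n)
\]
as the transform whose kernel is the push-forward of $\cP^{\boxtimes n}\otimes\wt W$ to $J\times X^n$. It sends the skyscraper sheaf $\C(p)$ to
\[
E_p:=\wt W\otimes\cL_p^{\boxtimes n}\,.
\]
The objects attached to a second complex $W'$ are denoted by $E'_p$. Another choice of Poincar\'e bundle precomposes $H_W$ with an autoequivalence, so the twist $T_W$ does not depend on this choice.

\subsection{Adjoint kernels}
Let $\kappa\in J$ be the class of $\omega_{X|D}=N^{-1}$ and let $t_\kappa$ be the translation by $\kappa$. By the universal property of the Poincar\'e bundle and \eqref{restriction}, there is a line bundle $A$ on $J$ with $\cP\otimes\omega_X\cong(t_\kappa\times\id)^*\cP\otimes A$.

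The Serre functor of $\D^b_{\sym_n}(X^n)$ is the tensor product by $\omega_X^{\boxtimes n}[2n]$, linearised by permuting the factors. With $\Psi:=t_{\kappa*}(-\otimes A^n)$ we get
\begin{equation}\label{omega}
H_W(-)\otimes\omega_X^{\boxtimes n}\cong H_W\Psi(-)\quad,\quad E_p\otimes\omega_X^{\boxtimes n}\cong E_{p+\kappa}\,.
\end{equation}
The Serre functor of $\D^b(J)$ is $[1]$. Since the two adjoints of $H_W$ differ by the Serre functors, taking left adjoints in \eqref{omega} gives an isomorphism of kernels
\begin{equation}\label{RL}
H_W^R\cong\Theta H_W^L\quad\text{where}\quad\Theta:=\Psi^{-1}[1-2n]\,.
\end{equation}

\section{Techniques and examples}

\subsection{The case $\ell=1$}
Let $W=\C$ be the simple module in degree zero. Then $E_p$ is the line bundle $\cL_p^{\boxtimes n}$ on $D^n$. On the surface we have
\[
\Ext^*_X(\cL_p,\cL_q)\cong\begin{cases}\C\oplus\C[-1]&\text{for $q=p$,}\\ \C[-1]\oplus\C[-2]&\text{for $q=p+\kappa$,}\\0&\text{else.}\end{cases}
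\]
The equivariant $\Ext$-groups from $E_p$ to $E_q$ are the $n$-th graded symmetric powers of these spaces. They are $\C\oplus\C[-1]$, $\C[1-2n]\oplus\C[-2n]$ and $0$, as Theorem A predicts. In the rest of this section we construct more complicated exceptional complexes.

\subsection{Rigid solutions of matrix equations}
Fix polynomials $f_1,g_1,\dots,f_d,g_d$ in $d$ non-commuting variables with coefficients in $\N$. A \textit{solution} over $\C$, or over the dual numbers $\C[\varepsilon]$, is a tuple $\xi=(U,x_1,\dots,x_d,L)$. Here $U$ is a free module of finite rank, the $x_j$ are endomorphisms of $U$, and $L\subset U$ is a direct summand of rank one. We require
\[
f_j(x)=g_j(x)\quad\text{for $j<d$}\quad,\quad \bigl(f_d(x)-g_d(x)\bigr)L=0\,.
\]
A solution over $\C$ is \textit{rigid} if only the scalars commute with all the $x_j$ and if every deformation of it over $\C[\varepsilon]$ is trivial. Two solutions are \textit{disjoint} if there is no non-zero linear map, in either direction, which intertwines their endomorphisms.

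\begin{lemma}\label{algebraic}
Let $d=1$ and let $f_1-g_1$ be irreducible over $\Q$. Every root $\alpha$ of $f_1-g_1$ gives a rigid solution $\xi_\alpha=(\C,\alpha,\C)$, and distinct roots give disjoint solutions.
\end{lemma}
\begin{proof}
This is immediate, since the roots are simple.
\end{proof}

When $m$ is finite we need one fixed system of equations. We take the relation of the Baumslag--Solitar group $BS(1,2)$ together with a fixed vector:
\begin{equation}\label{BS}
zx=x^2z\quad,\quad (z-1)L=0\,.
\end{equation}
For $k\ge2$ and a primitive $(2^k-1)$-th root of unity $\zeta$, we define a solution $\xi_\zeta$ of \eqref{BS} by
\[
U=\bigoplus_{i\in\Z/k}\C e_i\quad,\quad xe_i=\zeta^{2^i}e_i\quad,\quad ze_i=e_{i-1}\quad,\quad L=\C\cdot\sum_ie_i\,.
\]

\begin{lemma}\label{cyclotomic}
The solutions $\xi_\zeta$ are rigid. For every finitely generated field $F\subset\C$ there are $\zeta$ as above and $\sigma\in\Aut(\C/F)$ such that $\xi_\zeta$ and $\xi_{\sigma(\zeta)}$ are disjoint.
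\end{lemma}
\begin{proof}
The eigenvalues of $x$ are distinct and $z$ permutes the eigenlines transitively. Hence only the scalars commute with both.

In a deformation we can still diagonalise $x$, say with eigenvalues $\lambda_i$. The first equation of \eqref{BS} reads $z_{ji}(\lambda_i-\lambda_j^2)=0$. For $j\ne i-1$ the second factor is a unit, so $z_{ji}=0$. For $j=i-1$ the first factor is a unit, so $\lambda_i=\lambda_{i-1}^2$. Thus the $\lambda_i$ are roots of unity, which forces them to be constant. After rescaling the basis, $L$ is spanned by $\sum_ie_i$. The second equation then gives $z_{i-1,i}=1$, so the deformation is trivial.

The algebraic closure $F_0$ of $\Q$ in $F$ is a number field. The orbit of $\zeta$ under $\Aut(\C/F)$ has $[F_0(\zeta):F_0]\ge\varphi(2^k-1)/[F_0:\Q]$ elements, which is more than $k$ for large $k$. So some $\sigma(\zeta)$ is not of the form $\zeta^{2^i}$. Then the operators $x$ of $\xi_\zeta$ and $\xi_{\sigma(\zeta)}$ have no common eigenvalue.
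\end{proof}

\subsection{Exceptional representations of posets}
Let $\Sigma_r$ be the poset consisting of $r$ pairwise incomparable elements and a greatest element $*$.

\begin{prop}\label{staudt}
There are $r$ and $s$, depending only on the polynomials $f_j$ and $g_j$, and for every solution $\xi$ a representation $M(\xi)$ of $\Sigma_r\times\Sigma_s$ with the following properties.
\begin{enumerate}
\item If $\xi$ is rigid, then $M(\xi)$ is exceptional.
\item If $\xi$ and $\xi'$ are disjoint, then $\Hom(M(\xi),M(\xi'))=0$.
\item The construction commutes with automorphisms of $\C$.
\end{enumerate}
For the system \eqref{BS} one can take $r=22$ and $s=36$.
\end{prop}
\begin{proof}
\textit{The configuration.} Set $V=U^3$ and $k=\dim U$. A \textit{point} $[a:b:c]$ is an injective map $U\to V$, $u\mapsto(au,bu,cu)$. If two points $\mathsf q,\mathsf q'$ give an injective map $U^2\to V$, we call its image the \textit{line} $\langle\mathsf q,\mathsf q'\rangle$. Two lines which span $V$ meet in the image of a point. We write
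\[
\ph=[1:0:0]\,,\quad\pv=[0:1:0]\,,\quad\pp(a)=[a:a:1]\,,\quad\ps(a)=[1:a:0]\,.
\]

We build a list of labelled points, in which different labels may carry the same point. It starts with the frame $\ph,\pv,\pp(0),\pp(1)$ and the points $\ps(x_1),\dots,\ps(x_d)$. Every later point is \textit{constructed} as the intersection of two lines through earlier points. The first one is $\ps(1)=\langle\ph,\pv\rangle\cap\langle\pp(0),\pp(1)\rangle$. If $\pp(a)$ and $\pp(c)$ are in the list and $b\in\{1,x_1,\dots,x_d\}$, we can append the three points
\begin{equation}\label{step}
\begin{aligned}
\mathsf q&=[0:c:1]=\langle\pp(0),\pv\rangle\cap\langle\pp(c),\ph\rangle\,,\\
\mathsf q'&=[a:ba+c:1]=\langle\mathsf q,\ps(b)\rangle\cap\langle\pp(a),\pv\rangle\,,\\
\pp(ba+c)&=\langle\mathsf q',\ph\rangle\cap\langle\pp(0),\pp(1)\rangle\,.
\end{aligned}
\end{equation}
In each case the two lines exist and span $V$, whatever the values of $a,b,c$. A sequence of such steps, chosen independently of $\xi$, produces all the points $\pp(f_j(x))$ and $\pp(g_j(x))$. Let $r$ be the length of the final list.

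We record the following triples of points:
\begin{itemize}
\item[(a)] $(\ph,\pv,\ps(x_j))$ for $1\le j\le d$,
\item[(b)] for each constructed point, the two triples obtained by appending it to its two defining pairs,
\item[(c)] $(\pp(f_j(x)),\pp(g_j(x)),\pv)$ for $1\le j\le d$.
\end{itemize}
Their number is $s=d+2(r-4-d)+d=2r-8$.

Each triple $t$ gives a map $U^3\to V$, whose kernel we denote by $K_t$. In the cases (a) and (b) the last projection is an isomorphism $K_t\cong U$. In case (c) the first projection identifies $K_t$ with $\ker(f_j(x)-g_j(x))$. For the triple (c) with $j=d$ we replace $K_t$ by the subspace corresponding to $L$. Thus one $K_t$ has dimension $1$ and the other $2r-9$ have dimension $k$.

\textit{The representation.} The $r$ points define a representation $M_*$ of $\Sigma_r$ with the space $V$ at $*$. For a triple $t$, let $G_t$ be the representation of $\Sigma_r$ with $\C^3/\C(1,1,1)$ at $*$, the images of the three coordinate axes at the members of $t$, and zero elsewhere. Three distinct lines in a plane have no deformations and only scalar endomorphisms, so $G_t$ is exceptional.

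The space $\Hom(G_t,M_*)$ is the kernel of the map $U^3\to V$ given by $t$. Hence there are evaluation maps $M_t:=G_t\otimes K_t\to M_*$. Together they form a representation $M=M(\xi)$ of $\Sigma_r\times\Sigma_s$, and property (3) is clear.

\textit{Homomorphisms.} A morphism $M(\xi)\to M(\xi')$ is determined by its component $V\to V'$. As it preserves the frame, this component is $\phi^{\oplus3}$ for some $\phi\colon U\to U'$. As it preserves the points $\ps(x_j)$, we have $\phi x_j=x_j'\phi$. This proves (2) and shows that $\End(M)=\C$ for rigid $\xi$.

\textit{Deformations.} Consider a deformation of $M$ over $\C[\varepsilon]$. Since the $G_t$ are exceptional, it is given by deformed points together with deformed summands $K_t$ lying in the kernels of the deformed triples. We can normalise the frame. For a triple of type (a) or (b), the last projection of $K_t$ is still an isomorphism. So the last point still lies on the line through the first two, and $K_t$ is the whole kernel.

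Up to reparametrisation, the $d$ points following the frame therefore have the form $\ps(\tilde x_j)$. By induction, all constructed points are obtained from the $\tilde x_j$ by the formulae \eqref{step}. The triples (c) say that the $\tilde x_j$, together with the deformation of $L$, form a solution $\tilde\xi$. Thus the given deformation is $M(\tilde\xi)$. For rigid $\xi$ we conclude that $\Ext^1(M,M)=0$.

\textit{The Euler characteristic.} Viewing $M$ as a diagram of representations of $\Sigma_r$ gives an exact triangle
\[
\RHom(M,M)\to\RHom(M_*,M_*)\oplus\bigoplus_t\RHom(M_t,M_t)\to\bigoplus_t\RHom(M_t,M_*)\,.
\]
The representations of $\Sigma_r$ form a hereditary category, so $\Ext^i(M,M)=0$ for $i>2$. Their Euler form gives
\[
\chi(M_*,M_*)=(9+r-3r)k^2\,,\quad\chi(G_t,G_t)=1\,,\quad\chi(G_t,M_*)=6k+3k-9k=0\,.
\]
Hence $\chi(M,M)=(9-2r)k^2+(2r-9)k^2+1=1$. For rigid $\xi$ it follows that $\Ext^2(M,M)=0$, which proves (1).

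For \eqref{BS}, five steps \eqref{step} produce the monomials $x$, $zx$, $z$, $xz$ and $x^2z$. This gives $r=4+2+1+15=22$ and $s=36$.
\end{proof}

\subsection{Symmetrisation}

\begin{prop}\label{symmetrisation}
Let $n\ge5$, $w=\max\{r,s\}$ and $\ell=4w+1$. Every rigid solution $\xi$ gives a symmetric exceptional $\ell$-small complex $W(\xi)$, and the construction commutes with automorphisms of $\C$. If $\xi$ and $\xi'$ are disjoint, then
\[
\dim\Ext^1(W(\xi),W(\xi'))\ge2\,.
\]
\end{prop}
\begin{proof}
Let $Q$ be the poset opposite to $\Sigma_r\times\Sigma_s$ and let $q_0$ be its least element. The dual $M:=M(\xi)^\vee$ is an exceptional representation of $Q$ with $M_{q_0}\neq0$.

The opposite of $\Sigma_r$ is a full subposet of $\{1,\dots,w\}^2$ via $*\mapsto(1,1)$ and $i\mapsto(i,w+1-i)$. The same holds for $\Sigma_s$. After translating, $Q$ becomes a full subposet of
\[
\prod_{j=1}^4\{(j-1)w+1,\dots,jw\}\times\{0\}^{n-4}\subset B_\ell\,.
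\]
The last inclusion is where we use $n\ge5$. The subgroup $\sym_{n-4}$ fixes $Q$ pointwise.

Elements of distinct translates $gQ$, for $g\in\sym_n/\sym_{n-4}$, are incomparable. To see this, apply the monotone function $a\mapsto\lceil a/w\rceil$ to all coordinates. It sends $gQ$ to the single vector $g(1,2,3,4,0,\dots,0)$, and distinct permutations of a vector are incomparable.

Consider the $\sym_n$-invariant subposet $P=\{0\}\cup\bigcup_ggQ$ of $B_\ell$. Let $W^\circ$ be its symmetric representation with $\C$ at $0$ and $M\otimes M_{q_0}^\vee$ on each $gQ$, where $1\in\C$ is mapped to $\id\in M_{q_0}\otimes M_{q_0}^\vee$ at each $gq_0$. Define $M'$ and $W'^\circ$ in the same way from $\xi'$.

The radical of the projective representation of $P$ at $0$ is the direct sum of the projectives at the $gq_0$. Hence there is an exact triangle
\[
\RHom_P(W^\circ,W'^\circ)\to\C\oplus\bigoplus_g\RHom_Q(M,M')\otimes\Hom(M_{q_0}^\vee,M_{q_0}'^\vee)\to\bigoplus_gM'_{q_0}\otimes M_{q_0}'^\vee\,.
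\]
For $\xi=\xi'$, the second map restricts to an isomorphism $\End(M_{q_0}^\vee)\to M_{q_0}\otimes M_{q_0}^\vee$ on each summand indexed by $g$. So $W^\circ$ is exceptional. For disjoint $\xi$ and $\xi'$, the middle term has cohomology $\C$ in degree zero, while the last term has dimension at least $n!/(n-4)!$. So $\dim\Ext^1(W^\circ,W'^\circ)\ge2$.

Finally, let $W(\xi)$ be the derived left Kan extension of $W^\circ$ along $P\subset B_\ell$. This functor sends the projective at $a\in P$ to the projective at $a\in B_\ell$, so it is fully faithful. We compute it using the normalised bar resolution, which is finite, $\sym_n$-equivariant and compatible with automorphisms of $\C$.
\end{proof}

\section{Proof of the main results}

\subsection{Computation of the extension groups}

\begin{lemma}\label{diagonal}
Let $G$ be a bounded complex of finite-dimensional graded modules over $S/(y_1^\ell,\dots,y_n^\ell)$ with degrees in $[-\ell,\ell-1]^n$. If $p=-j\kappa$ for an integer $j\in[-\ell,\ell-1]$, then
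\[
\Ho^*(Z,\wt G\otimes\cL_p^{\boxtimes n})\cong\Ho^*(G_{(j,\dots,j)})\otimes\Ho^*(D^n,\reg)\,,
\]
naturally in $G$. For all other $p\in J$ the left-hand side vanishes.
\end{lemma}
\begin{proof}
Filter $G$ by total degree. The subquotients are direct sums of the complexes of vector spaces $G_c$, with all $y_i$ acting by zero. The corresponding pieces of $\wt G\otimes\cL_p^{\boxtimes n}$ are tensor products of $G_c$ with line bundles on $D^n$ whose $i$-th factor has class $p+c_i\kappa\in J$.

By the K\"unneth formula, such a piece has no cohomology unless $p+c_i\kappa=0$ for all $i$. As $m>2\ell$, the equation $p+j\kappa=0$ has at most one solution $j\in[-\ell,\ell-1]$. So at most the piece with $c=(j,\dots,j)$ contributes.
\end{proof}

\begin{prop}\label{ext}
For $\ell$-small complexes $W$ and $W'$, the non-equivariant extension groups are
\[
\Ext^*_{X^n}(E_p,E'_q)\cong\begin{cases}
\Ext^*(W,W')\otimes\Ho^*(D^n,\reg)&\text{for $q=p$,}\\
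\bigl(\Ext^*(W',W)\otimes\Ho^*(D^n,\reg)\bigr)^\vee[-2n]&\text{for $q=p+\kappa$,}\\
0&\text{else.}\end{cases}
\]
If $W$ is exceptional, the map $\Ho^*(Z,\reg_Z)\to\Ext^*_{X^n}(E_p,E_p)$, $\beta\mapsto\beta\otimes\id$, is an isomorphism.
\end{prop}
\begin{proof}
Let $S\otimes\wedge^\bullet\C^n\otimes W\to W$ be the Koszul resolution of $W$ by free modules, and set
\[
G:=\Hom_S^\bullet(S\otimes\wedge^\bullet\C^n\otimes W,W')\,.
\]
Then $\Ho^*(G_0)=\Ext^*(W,W')$. Every degree of $G$ has the form $b-a-e$ with $a,b\in B_\ell$ and $e\in\{0,1\}^n$, so Lemma \ref{diagonal} applies to $G$. If such a degree equals $(j,\dots,j)$, then $0=\min_ib_i=j+\min_i(a_i+e_i)$. As $\min_ia_i=0$, this gives $j\in\{0,-1\}$.

Since $D$ is a curve, $\cL_p$ extends to a line bundle on the formal completion of $X$ along $D$. Tensoring by the box power of this extension is an autoequivalence of the category of coherent sheaves supported on $D^n$. The bounded derived category of that category is a full subcategory of $\D^b(X^n)$. Therefore
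\[
\Ext^*_{X^n}(E_p,E'_q)\cong\Ext^*_{X^n}(\wt W,\wt W'\otimes\cL_{q-p}^{\boxtimes n})\cong\Ho^*(Z,\wt G\otimes\cL_{q-p}^{\boxtimes n})\,.
\]
Lemma \ref{diagonal} now gives the first and the third case. The second case follows from the first by Serre duality and \eqref{omega}.

For $W=W'$, the identity defines a morphism of complexes $S/(y_1^\ell,\dots,y_n^\ell)\to G$, which induces the map $\beta\mapsto\beta\otimes\id$. If $W$ is exceptional, this morphism is a quasi-isomorphism in multidegree $0$. The last assertion follows from the naturality in Lemma \ref{diagonal}.
\end{proof}

\subsection{The cotwist}

\begin{proof}[Proof of Theorem A]
Write $H=H_W$. We first show that $H$ induces isomorphisms
\begin{equation}\label{KS}
\Ext^*_J(\C(p),\C(p))\xrightarrow{\ \cong\ }\Ext^*_{X^n}(E_p,E_p)^{\sym_n}\,.
\end{equation}
By Proposition \ref{ext} and \eqref{restriction}, the right-hand side is $(\wedge^*\C^n)^{\sym_n}$, where $\C^n=\Ho^1(D^n,\reg)$ is the permutation representation. Write $\C^n=\C\oplus\varrho$. For $1\le i\le n-1$ the representation $\wedge^i\varrho$ is irreducible and non-trivial; compare \cite[Section 3.2]{Kru2}. So the invariants are spanned by $1$ and $\sum_i\pr_i^*\beta$, for any non-zero $\beta\in\Ho^1(\reg_{\ell D})$.

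Let $\beta$ be the Kodaira--Spencer class of $\cP$ at $p$. It is non-zero because $\cP$ restricts to a Poincar\'e bundle. The first-order deformation of $E_p$ given by our kernel is the tensor product of $\wt W$ with that of $\cL_p^{\boxtimes n}$. Thus $H$ sends a generator of $\Ext^1(\C(p),\C(p))$ to $(\sum_i\pr_i^*\beta)\otimes\id$. This proves \eqref{KS}.

By adjunction and Proposition \ref{ext}, the object $H^RH(\C(p))$ is supported in $\{p,p-\kappa\}$. By \eqref{KS}, the unit $\C(p)\to H^RH(\C(p))$ is an isomorphism near $p$. Hence the kernel of the cotwist $C$ is supported on the graph of $t_{-\kappa}$. This graph is disjoint from the diagonal, so
\[
H^RH\cong\id\oplus\, C\,.
\]
The same argument for the counit gives $H^LH\cong\id\oplus\, C'$, where the kernel of $C'$ is supported on the graph of $t_\kappa$.

Now \eqref{RL} yields $\id\oplus\, C\cong\Theta\oplus\Theta C'$. The kernel of $\Theta$ lies on the graph of $t_{-\kappa}$ and that of $\Theta C'$ lies on the diagonal. Comparing supports, we get $C\cong\Theta$. So $C$ is an equivalence of the asserted form, and $H^R\cong CH^L$ by \eqref{RL}.
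\end{proof}

Together with \eqref{TH} this gives
\begin{equation}\label{values}
T_W(E_p)\cong E_{p-\kappa}[2-2n]\,.
\end{equation}
Let $Y_D\subset X^{[n]}$ be the locus of subschemes supported on $D$. It has codimension $n\ge2$. The equivalence \eqref{BKRH} preserves supports over the symmetric product, so the image of $H_W$ is supported on $Y_D$. Consequently, $T_W$ fixes the skyscraper sheaves of the points outside of $Y_D$, and $\reg\to T_W(\reg)$ is an isomorphism outside of $Y_D$.

\subsection{Distinguishing the twists}

\begin{prop}\label{distinct}
Let $W$ and $W'$ be symmetric exceptional $\ell$-small complexes such that $\Ext^*(W,W')$ and $\Ext^*(W',W)$ both have dimension at least two.
\begin{enumerate}
\item No $E_p$ is isomorphic to a shift of some $E'_q$.
\item There is no standard autoequivalence $\Phi$ of $\D^b(X^{[n]})$ with $T_{W'}\cong\Phi\, T_W$.
\end{enumerate}
\end{prop}
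\begin{proof}
By Proposition \ref{ext}, the space $\Ext^*_{X^n}(E_p,E_p)$ has dimension $2^n$. The dimension of $\Ext^*_{X^n}(E_p,E'_q)$ is either zero or at least $2^{n+1}$. This proves (1).

Suppose that $\Phi$ is as in (2). It fixes the skyscraper sheaves of the points outside of $Y_D$, so it is the tensor product by a line bundle. Evaluating on $\reg$ shows that this line bundle is trivial outside of $Y_D$, hence trivial. Thus $T_{W'}\cong T_W$.

Write $H'=H_{W'}$. By \eqref{values} there is now an exact triangle
\[
H'H'^R(E_p)\to E_p\to E_{p-\kappa}[2-2n]\,.
\]
As $m>2$, we have $-\kappa\notin\{0,\kappa\}$, so the second map vanishes by Proposition \ref{ext}. Hence $E_p$ is a direct summand of $H'H'^R(E_p)$.

By the same proposition, $H'^R(E_p)$ has finite support. As $J$ is a curve, it is a direct sum of shifted indecomposable torsion sheaves $F_i$. The supports of $F_i$ and $\Theta F_i$ are disjoint, so $\End(H'F_i)\cong\End(F_i)$ is a local ring. By the Krull--Schmidt property, $E_p\cong H'F_i$ for some $i$. Then $\End(F_i)=\C$, so $F_i$ is a shifted skyscraper sheaf. This contradicts (1).
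\end{proof}

\subsection{The Galois action}
Let $X$ and $D$ be defined over $F\subset\C$. Then $J$, $X^{[n]}$ and the kernel of \eqref{BKRH} are defined over $F$ as well. Conjugation of kernels by $\sigma\in\Aut(\C/F)$ commutes with convolutions, adjoints and cones. It therefore acts on $\Aut(\D^b(X^{[n]}))$ by a group automorphism, which preserves the identity component. The conjugate of a Poincar\'e bundle is again a Poincar\'e bundle, so the definition in Section \ref{kernel} gives
\begin{equation}\label{galois}
\sigma(T_W)\cong T_{\sigma(W)}\,.
\end{equation}

\begin{proof}[Proof of Theorem C]
Suppose that the classes of finitely many autoequivalences generate $\pi_0\Aut(\D^b(X^{[n]}))$. Choose a finitely generated field $F\subset\C$ over which $X$, $D$ and the kernels of these autoequivalences are defined. Then $\Aut(\C/F)$ acts trivially on $\pi_0\Aut(\D^b(X^{[n]}))$.

Choose $\zeta$ and $\sigma$ as in Lemma \ref{cyclotomic}. Proposition \ref{symmetrisation} gives complexes $W=W(\xi_\zeta)$ and $\sigma(W)=W(\xi_{\sigma(\zeta)})$ which are $\ell$-small for $\ell=4\cdot36+1=145$. As $m\ge300>2\ell$, Theorem A applies to them. They also satisfy the hypothesis of Proposition \ref{distinct}. By \eqref{galois}, the classes of $T_W$ and $\sigma(T_W)$ are therefore distinct. This contradiction proves (1).

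For (2), let $\alpha$ be an algebraic number with $\sigma(\alpha)\ne\alpha$. Write its minimal polynomial over $\Z$ as a difference $f_1-g_1$ of polynomials with coefficients in $\N$. As $m=\infty$, there is no restriction on $\ell$. By Lemma \ref{algebraic} and the same argument as above, $\sigma$ moves the class of $T_{W(\xi_\alpha)}$.
\end{proof}

\section{Interpretation of the results}

\subsection{Comparison with the Nakajima twists}

\begin{proof}[Proof of Corollary B]
The images of the Nakajima $\P$-functors are supported on the locus of non-reduced subschemes. So the Nakajima twists fix the skyscraper sheaves of reduced subschemes.

Since $\omega_{X|D}$ is non-trivial, $X$ is neither a K3 nor an abelian surface. For such a surface, every automorphism of $X^{[n]}$ descends to the symmetric product by \cite[Theorem 5.1]{Sar}, and hence preserves the locus of reduced subschemes. It follows that every element of $\Aut^{st+H}$ sends the skyscraper sheaves of reduced subschemes to shifts of such sheaves.

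Let $W=\C$ and let $y\in X^{[n]}$ consist of $n$ distinct points of $D$. Suppose that $T_W(\C(y))\cong\C(y')[j]$. Then the images of all nearby skyscraper sheaves are also concentrated in degree $-j$; see \cite[Corollary 6.14]{Huy}. As $T_W$ fixes those outside of $Y_D$, we get $j=0$.

On $X^n$, the sheaf $E_p$ is a line bundle on a smooth subvariety of codimension $n$. Skyscraper sheaves on $X^{[n]}$ correspond to sheaves of finite length, and $\C(y)$ corresponds to a free orbit in $D^n$. Hence $\Ext^n(E_p,\C(y))\ne0$, while $\Ext^i(E_{p-\kappa},\C(y'))=0$ for $i>n$. But by \eqref{values},
\[
\Ext^n(E_p,\C(y))\cong\Ext^{3n-2}(E_{p-\kappa},\C(y'))\,.
\]
This is a contradiction for $n\ge2$, so $T_W\notin\Aut^{st+H}$.
\end{proof}

The further autoequivalences predicted in \cite[Section 5.9]{Kru2} are required to fix the skyscraper sheaves of reduced subschemes. Adjoining them would therefore not change the conclusion.

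\subsection{Stability conditions}

\begin{proof}[Proof of Corollary D]
As $X$ is rational, $\D^b(X^{[n]})$ has a full exceptional collection containing $\reg$; see \cite[Section 4]{KS}. Suitable shifts of its members are the simple objects of the heart of a stability condition $\tau$; see \cite[Section 3]{Mac}.

Suppose that there are only finitely many components. Then the orbit of $\tau$ under $\Aut(\D^b(X^{[n]}))$ lies in the components of finitely many points $\Phi_i(\tau)$. Choose a finitely generated field $F$ over which $X$, $D$, the exceptional collection and the $\Phi_i$ are defined.

The group $\Aut(\C/F)$ acts trivially on $\K(X^{[n]})$. So it acts on $\Stab(X^{[n]})$ by homeomorphisms preserving central charges, and it fixes the $\Phi_i(\tau)$. The central charge map is a local homeomorphism by \cite{Bri}, so the fixed locus of each element is open and closed. Hence $\Aut(\C/F)$ fixes the whole orbit of $\tau$.

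Take $W=W(\xi_\zeta)$, $\sigma$ and $W'=\sigma(W)$ as in the proof of Theorem C. Then $\sigma$ preserves the heart of $T_W(\tau)$. Its simple objects have distinct classes in $\K(X^{[n]})$, so $\sigma$ fixes each of them. In particular,
\[
T_W(\reg)\cong T_{W'}(\reg)\,.
\]

The only diagonal degree in $B_\ell$ is $0$, and $W_0=\C$ is the trivial representation. By Lemma \ref{diagonal}, we have $\Ext^*(\reg,E_p)=0$ for $p\ne0$. By the same lemma and \eqref{KS}, the equivariant group $\Ext^*(\reg,E_0)$ is free over $\Ext^*(\C(0),\C(0))$ on one generator of degree zero. Thus $H_W^L(\reg)\cong\C(0)$, and \eqref{RL} gives an exact triangle
\[
\reg\to T_W(\reg)\to E_{-\kappa}[2-2n]\,.
\]
Since $\Ext^*(\reg,E_{-\kappa})=0$, the first map spans $\Hom(\reg,T_W(\reg))$. So the object $T_W(\reg)$ determines $E_{-\kappa}$. The same holds for $W'$, hence $E_{-\kappa}\cong E'_{-\kappa}$. This contradicts Proposition \ref{distinct}.
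\end{proof}

\subsection{Some open questions}
The bound $m\ge300$ comes from our encoding of \eqref{BS}, and we have not tried to optimise it. For $n=2,3,4$, Theorem A gives new autoequivalences, but our method does not decide whether the group is finitely generated.

Our construction needs a curve on which $\omega_X$ is non-trivial of degree zero. It therefore does not determine $\Aut(\D^b(X^{[n]}))$ when $\omega_X$ is ample, anti-ample or trivial. In particular, it neither proves nor refutes Krug's conjecture under its original hypothesis. Among the general blow-ups of the plane, Theorem C leaves the del Pezzo surfaces as the only ones for which $\pi_0\Aut(\D^b(X^{[n]}))$ can be finitely generated for some $n\ge5$.

\end{document}
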